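\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\PP{{\mathbb P}}
\def\bP{{\mathbf P}}
\def\RR{{\mathbb R}}
\def\vep{\varepsilon}

\title[Counting in acylindrically hyperbolic groups]{A random walk model for counting in acylindrically hyperbolic groups with any generating set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a uniformly chosen element of a large ball in an acylindrically hyperbolic group, for an arbitrary finite generating set. We prove that, up to factors of tight length on both sides, it is the position of a random walk that travels along geodesics. As consequences, pseudo-Anosov mapping classes are exponentially generic in every Cayley graph, and their translation lengths on the curve graph satisfy a central limit theorem.
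\end{abstract}

\maketitle

\section{Introduction and statement}

There are two classical ways to choose a random element of a finitely generated group: to run a random walk, or to pick uniformly from a large ball. For groups acting on hyperbolic spaces, the first model is well understood. The second is understood for hyperbolic groups through Cannon's automaton~\cite{Can}. Much less is known for mapping class groups, where Farb~\cite{Far} conjectured that most elements of a ball are pseudo-Anosov.

The aim of this paper is to reduce the second model to the first, for all acylindrically hyperbolic groups and all finite generating sets.

Throughout, $G$ is a group with a finite symmetric generating set $S$. We write $|g|$ for the word length, $d_S$ for the word metric, and $B_n$, $G_n$ for the ball and the sphere of radius $n$. The \emph{growth rate} of a set $A$ of group elements, or of words, is
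$$
h(A)=\limsup_{n\to\infty}\frac1n\log\#\{a\in A:|a|=n\},
$$
and $h=h(G)$. We let $g_n$ be a uniformly chosen element of $B_n$.

The group $G$ is \emph{acylindrically hyperbolic}~\cite{Osi} if it acts by isometries on a geodesic hyperbolic space so that:
\begin{enumerate}
\item the action is \emph{non-elementary}: there are two loxodromic elements which are independent, that is, have no common fixed point at infinity;
\item the action is \emph{acylindrical}: for every $r$ there is $D(r)>0$ such that, if $d(x,y)\ge D(r)$, then at most $D(r)$ elements move both $x$ and $y$ by at most $r$.
\end{enumerate}
Mapping class groups of closed surfaces of genus at least two are examples, and so is $\mathrm{Out}(F_k)$ for $k\ge3$.

Counting theorems have mostly been proved under an extra hypothesis on the word metric. Calegari and Fujiwara~\cite{CF}, and Gekhtman, Taylor and Tiozzo~\cite{GTT1,GTT2}, obtain genericity and central limit theorems from a finite automaton of geodesics. Arzhantseva, Cashen and Tao~\cite{ACT} and Yang~\cite{Ya} obtain growth tightness and exponential genericity from a strongly contracting element. For a general generating set of a mapping class group no such automaton is known, and pseudo-Anosov axes can fail to be strongly contracting~\cite{RV}. Exponential bounds were proved for specially chosen generating sets in~\cite{Ch1,DMZ}. For arbitrary generating sets, Choi~\cite{Ch2,Ch3} proved Farb's conjecture and the genericity of Morse elements in acylindrically hyperbolic groups, without an exponential rate. These are the strongest results known to us; the latest dates from 2025.

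Given a probability measure $\mu$ on $G$, let $Z_k=u_1\cdots u_k$ be the random walk with independent steps of law $\mu$. Let $Z(n)$ be its last position before it first leaves $B_n$. We call a set $\Gamma\subset G$ \emph{large} if there is $c>0$ such that every finite $A\subset G$ has a subset $A'$ with $\#A'\ge c\,\#A$ and $aA'a'\subset\Gamma$ for some $a,a'\in G$.

In all the statements below, $G$ is acylindrically hyperbolic and $S$ is arbitrary.

\begin{main}\label{m.A}
There is a probability measure $\mu$ on $G$, with a finite exponential moment, such that:
\begin{enumerate}
\item the support of $\mu$ freely generates a large semigroup, on which word length is additive;
\item for every $\vep>0$ there is $R$ such that, for every $n$, one can couple $g_n$ and $Z(n)$ so that
$$
\PP\big(g_n\in B_R\,Z(n)\,B_R\big)\ge1-\vep .
$$
\end{enumerate}
\end{main}

The measure comes from the following decomposition of $G$.

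\begin{main}\label{m.B}
There are finitely many triples $(\cP_j,\cG_j,\cS_j)$ of nonempty subsets of $G$ with the following properties.
\begin{enumerate}
\item Each product $pu_1\cdots u_ks$, with $k\ge0$, $p\in\cP_j$, $u_i\in\cG_j$ and $s\in\cS_j$, has length $|p|+\sum|u_i|+|s|$. Different data $(j,p,u_1,\dots,u_k,s)$ give different elements.
\item If $\cD$ is the set of these products, then $\cD^c$ and all the sets $\cP_j,\cG_j,\cS_j$ have growth rate smaller than $h$.
\item The weights $\mu_j(u)=e^{-h|u|}$ form a probability measure on $\cG_j$.
\item The semigroup $\Gamma_j$ generated by $\cG_j$ is large.
\end{enumerate}
\end{main}

Any one of the $\mu_j$ can be used in Theorem~\ref{m.A}. We deduce two corollaries.

\begin{maincor}\label{m.C}
Consider any non-elementary action of $G$ on a geodesic hyperbolic space $X$. Fix $o\in X$ and let $\ell_X(g)=\lim_k d_X(o,g^ko)/k$. There are $\vep,\lambda>0$ and $\sigma\ge0$ such that:
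\begin{enumerate}
\item $\PP(\ell_X(g_n)\le\vep n)=O(e^{-\vep n})$;
\item both $(d_X(o,g_no)-\lambda n)/\sqrt n$ and $(\ell_X(g_n)-\lambda n)/\sqrt n$ converge in law to $\mathcal N(0,\sigma^2)$.
\end{enumerate}
\end{maincor}

Take for $X$ the curve graph~\cite{MM} or the free factor graph~\cite{BF}. Then (1) shows that pseudo-Anosov classes and fully irreducible automorphisms are exponentially generic for every finite generating set. The variance in (2) can vanish, for instance when $X$ is the Cayley graph of a hyperbolic group. We do not determine when this happens.

\begin{maincor}\label{m.D}
\begin{enumerate}
\item There are $\vep>0$ and a periodic sequence $c_n\ge1$ such that $\#G_n=c_ne^{hn}+O(e^{(h-\vep)n})$.
\item $G$ is growth tight: its quotient by any infinite normal subgroup has growth rate smaller than $h$, with respect to the image of $S$.
\item For every subadditive $\phi:G\to\RR$, the ratio $\phi(g_n)/n$ converges in probability to a constant.
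\end{enumerate}
\end{maincor}

Part (3) applies to displacement in Teichm\"uller space, to any other word length, and to the logarithm of the norm in any linear representation.

Our strategy is the one that Pacifico, Yang and Yang~\cite{PYY} use for Lorenz attractors, building on Climenhaga and Thompson~\cite{CT}. They require specification at one scale only, on a good core of orbit segments selected by hyperbolic times. The other segments linger near the singularities and carry less pressure. For us, the singularities are the long stretches in which a word geodesic makes no progress in the hyperbolic space. We show that at two-sided hyperbolic times the Cayley graph has a bottleneck of fixed size, and there geodesics can be glued exactly.

Several other ideas are borrowed. The passage from specification to a renewal structure is in the spirit of~\cite{Cl}, and our cuts resemble the cone points of~\cite{CIV}. The states in Section~\ref{s.gap} adapt Cannon's cone types. Loop semigroups and the comparison of maximal components appear, for finite automata, in~\cite{CF,GTT1,GTT2}. The use of acylindricity in Lemma~\ref{l.gate}(c) follows~\cite{MS}, and is also central to~\cite{Ch2,Ch3}.

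\section{A criterion for a renewal decomposition}

The main tool is a criterion about sets of words. Let $\cL$ be a set of words in a finite alphabet. Suppose that in each $w\in\cL$ some of the times $1,\dots,|w|-1$ are declared to be \emph{cuts}, and that each cut is labelled by a \emph{state} from a fixed finite set. Cutting the words of $\cL$ at all their cuts produces the \emph{pieces}. A word without cuts is itself a piece.

\begin{theorem}\label{t.criterion}
Let $h>0$, and suppose that:
\begin{enumerate}[label={(\Roman*)}]
\item whenever $u_1v_1,u_2v_2\in\cL$ have cuts with the same state at the times $|u_1|$ and $|u_2|$, the word $u_1v_2$ is in $\cL$, and its labelled cuts are those of $u_1v_1$ along $u_1$ together with those of $u_2v_2$ along $v_2$;
\item the number of words of length $n$ in $\cL$ lies between $e^{hn}$ and $Ce^{hn}$;
\item the set of pieces has growth rate smaller than $h$.
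\end{enumerate}
Then there are finitely many triples $(\cP_j,\cG_j,\cS_j)$ of nonempty sets of words with the following properties. The concatenations $pu_1\cdots u_ks$ belong to $\cL$, have cuts between consecutive factors, and determine the data $(j,p,u_1,\dots,u_k,s)$. The remaining words of $\cL$, and the sets $\cP_j,\cG_j,\cS_j$, have growth rate smaller than $h$. Finally, $\sum_{u\in\cG_j}e^{-h|u|}=1$.
\end{theorem}

\begin{proof}
Form a directed graph on the states that occur. It has one edge from $q$ to $q'$ for each piece that occurs between consecutive cuts with these states. By (I) and induction, the words with at least one cut correspond bijectively to the sequences made of an initial piece, a path, and a final piece, with matching states.

Let $M(t)$ be the matrix whose $(q,q')$ entry is the sum of $e^{-t|m|}$ over the edges $m$ from $q$ to $q'$. By (III), it is finite and continuous near $t=h$. By (II), the series $\sum_{w\in\cL}e^{-t|w|}$ converges exactly when $t>h$. Hence the spectral radius of $M(t)$ is smaller than $1$ for $t>h$, and equals $1$ for $t=h$.

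Choose one state $q_j$ in each strongly connected component on which $M(h)$ has spectral radius $1$. Let $\cG_j$ be the set of words spelled by the first-return loops at $q_j$. The series $\sum_kM(t)^k_{q_jq_j}$ converges for $t>h$ and diverges at $t=h$. Therefore $\sum_{u\in\cG_j}e^{-h|u|}=1$.

By the Perron--Frobenius theorem, deleting all the $q_j$ leaves a matrix of spectral radius smaller than $1$ at $t=h$, and so also at some $t<h$. Thus the paths whose interior avoids the $q_j$ have growth rate smaller than $h$. In particular $h(\cG_j)<h$, and so $\sum_kM(t)^k_{q_jq_j}\ge c/(t-h)$ for $t>h$ close to $h$. A path from $q_i$ to $q_j$ with $i\ne j$ would now give $\sum_{w\in\cL}e^{-t|w|}\ge c(t-h)^{-2}$, contrary to (II). So each word visits at most one of the $q_j$.

Let $\cP_j$ consist of the prefixes that end at the first visit to $q_j$, and $\cS_j$ of the suffixes that start at the last visit. All the assertions follow.
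\end{proof}

\section{Proof of the main theorems}

Order $S$, and order words by length and then lexicographically. The \emph{normal form} of $g$ is the least word representing it. Let $\cL$ be the set of normal forms, which we identify with $G$. It is closed under taking subwords. We will check the hypotheses of Theorem~\ref{t.criterion} for $\cL$: (II) in Section~\ref{s.spec}, and (I) and (III) in Section~\ref{s.gap}. Section~\ref{s.unique} then shows that the resulting random walks agree up to bounded errors.

By~\cite{Bal}, $G$ has a possibly infinite generating set whose Cayley graph $Y$ is quasi-isometric to a tree, and on which the action is acylindrical and non-elementary. Adding $S$ to this generating set preserves these properties. Every word in $S$ then traces an edge path in $Y$. Write $d$ for the metric of $Y$, put $\|g\|=d(1,g)\le|g|$, and set
$$
(x|z)_y=\tfrac12\big(d(x,y)+d(y,z)-d(x,z)\big),\qquad (x|z)=(x|z)_1 .
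$$
Since $Y$ is a quasi-tree, there is $\delta$ such that $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all points, and
\begin{equation}\label{e.neck}
\text{every edge path from $x$ to $z$ has a vertex within $(x|z)_y+\delta$ of $y$.}
\end{equation}
We write $\bP_n$ for the uniform law on $G_n$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{The specification property}\label{s.spec}

Let $F$ consist of the $m$-th powers of five pairwise independent loxodromic elements. There is $K$, independent of $m$, such that for every $x\in G$ each of the inequalities
\begin{equation}\label{e.schottky}
(x|f)\le K,\qquad (x|f^{-1})\le K
\end{equation}
fails for at most one $f\in F$. Fix $m$ so that $\|f\|>2K+\delta+D(6K+4\delta)$ for all $f\in F$.

A \emph{junction} of $g$ is a triple $(p,f,q)$ with $g=pfq$, $f\in F$, $(p^{-1}|f)\le K$ and $(f^{-1}|q)\le K$. By~\eqref{e.schottky}, any $p$ and $q$ can be glued by a junction. The glued word need not be a geodesic.

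\begin{lemma}\label{l.junction}
A junction satisfies $(1|g)_p\le K+\delta$ and $(1|g)_{pf}\le K+\delta$. An element $g$ has at most $C$ junctions with a given value of $\|p\|$, and at most $C(|g|+1)$ junctions in all.
\end{lemma}

\begin{proof}
We have $(1|pf)_p\le K$ and $(pf|g)_p\ge\|f\|-K>K+\delta$. This forces $(1|g)_p\le K+\delta$. The second inequality is symmetric.

Let $(p,f,q)$ and $(p',f,q')$ be junctions with $\|p\|=\|p'\|=r$. Then $(p|g)$ and $(p'|g)$ are at least $r-K-\delta$, so $d(p,p')\le2K+4\delta$. Similarly $(pf|g)$ and $(p'f|g)$ are at least $r+\|f\|-3K-\delta$, so $d(pf,p'f)\le6K+4\delta$. Acylindricity bounds the number of possible elements $p'p^{-1}$. The last claim follows because $\|p\|\le\|g\|+K+\delta$.
\end{proof}

\begin{theorem}\label{t.count}
For all $n\ge0$, $r\ge1$ and $x\in G$,
\begin{gather}
e^{hn}\le\#G_n\le C_0e^{hn},\label{e.pure}\\
\textstyle\sum_{k\ge0}\bP_k(\|g\|\le r)\le Cr,\label{e.slow}\\
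\bP_n\big((g|x)\ge r\big)\le Ce^{-cr}.\label{e.shadow}
\end{gather}
\end{theorem}

We claim no novelty for~\eqref{e.pure}; related gluing arguments appear in~\cite{Fu}. We prove it with the differential inequality used for high-dimensional self-avoiding walks~\cite{MaSl}.

\begin{proof}
Let $\chi(t)=\sum_ge^{-t|g|}$ for $h<t\le h+1$. Each pair $(p,q)$ gives a junction of an element of length at most $|p|+|q|+C$. By Lemma~\ref{l.junction},
$$
\chi(t)^2\le C\sum_g(|g|+1)e^{-t|g|}\le-C\chi'(t).
$$
Thus $(1/\chi)'\ge c$, and $\chi(t)\le C/(t-h)$. Put $a_i=e^{-hi}\#G_i$. Taking $t=h+1/n$ gives $\sum_{i\le n}a_i\le Cn$, so $a_i+a_{n-i}\le C$ for some $i\le n$. By submultiplicativity, $1\le a_n\le a_ia_{n-i}$. This proves~\eqref{e.pure}.

Gluing only the pairs with $\|p\|\le r$ gives $\chi(t)\sum_{\|p\|\le r}e^{-t|p|}\le Cr\chi(t)$. Letting $t$ decrease to $h$ proves~\eqref{e.slow}.

For~\eqref{e.shadow}, give each $g\in G$ the mass $(2\#S)^{-\max(|g|-n,0)}$. The total mass is at most $Ce^{hn}$. Let $W(r)$ be the mass of $\{g:(g|x)\ge r\}$, with $r$ an integer, and take $g$ in this set. Let $y$ be the vertex at distance $r$ from $1$ on a geodesic of $Y$ from $1$ to $x$. Then $(1|g)_y\le\delta$. By~\eqref{e.neck}, the normal form of $g$ splits as $pq$ with $d(p,y)\le2\delta$.

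Choose $f$ so that $(p,f,q)$ is a junction of $g'=pfq$, and $(x^{-1}p,f,q)$ is a junction of $x^{-1}g'$. This excludes at most three elements of $F$. Since
$$
(g'|x)=\|p\|-(1|g')_p-(1|x)_p+(x|g')_p,
$$
we have $|(g'|x)-r|<k_0$ for a fixed integer $k_0$. By Lemma~\ref{l.junction}, the map $g\mapsto g'$ is at most $C$-to-one. Also $|g'|\le|g|+C$. Hence
$$
W(r+k_0)\le W(r)\le C\big(W(r-k_0)-W(r+k_0)\big).
$$
Iterating gives $W(r)\le Ce^{-cr}W(0)$.
\end{proof}

If a word with law $\bP_n$ is split into consecutive subwords of lengths $n_1,\dots,n_k$, then~\eqref{e.pure} gives the pointwise bound
\begin{equation}\label{e.product}
\bP_n\le C_0^k\,\bP_{n_1}\otimes\dots\otimes\bP_{n_k}.
\end{equation}

\subsection{The shadowing property}

Let $\kappa\ge K+\delta$ and an integer $N\ge1$ be given. They will be chosen in Theorem~\ref{t.gap}. Put
$$
r_0=\kappa+\delta,\qquad \rho=2r_0+D(2r_0).
$$
Let $w$ be any word of length $n$, not necessarily geodesic, and let $\gamma_0,\dots,\gamma_n$ be the path it traces. A time $t\in[N,n-N]$ is a \emph{gate} if
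$$
(\gamma_{t-N}|\gamma_{t+N})_{\gamma_t}\le\kappa
\quad\text{and}\quad
d(\gamma_i,\gamma_t)>\rho\ \text{ whenever }|i-t|\ge N.
$$
A gate remains a gate in the inverse word, and in any subword containing $[t-N,t+N]$.

The multiples of $N$ in $[N,n-N]$ are the \emph{block times}. A block time $t$ is a \emph{cut} if gates form a strict majority in every interval of block times having $t$ as an endpoint. In particular, a cut is a gate. The cuts are our two-sided hyperbolic times.

\begin{lemma}\label{l.gate}
\begin{enumerate}[label={(\alph*)}]
\item If $t$ is a gate, then every edge path from $\{\gamma_i:i\le t-N\}$ to $\{\gamma_i:i\ge t+N\}$ passes within $r_0$ of $\gamma_t$. These two sets are more than $\rho$ apart.
\item Let $\eta$ be an edge path from $\gamma_0$ that passes within $r_0$ of $\gamma_n$. For each gate $s$ there is a first time $\theta(s)$ with $d(\eta_{\theta(s)},\gamma_s)\le r_0$. If $s'\ge s+N$ is another gate, then $\theta(s)\le\theta(s')$.
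\item For every $\Lambda$ there is $R(\Lambda)$ with the following property. If, in (b), $\eta$ is traced by a word in $S$, and $s'-s\le\Lambda$ and $\theta(s')-\theta(s)\le\Lambda$, then $d_S(\eta_{\theta(s)},\gamma_s)\le R(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend the path along $\gamma$ to a path from $\gamma_{t-N}$ to $\gamma_{t+N}$. The added parts stay more than $\rho$ away from $\gamma_t$, so~\eqref{e.neck} gives the first claim. The original path therefore has length greater than $2(\rho-r_0)\ge\rho$.

(b) Let $z$ be $\gamma_n$ or $\gamma_{s'}$. Stop $\eta$ when it first comes within $r_0$ of $z$, and join it to $z$ by a geodesic of $Y$. That geodesic stays more than $\rho-r_0\ge r_0$ away from $\gamma_s$. Now apply (a).

(c) Translate so that $\gamma_s=1$, and write $x=\eta_{\theta(s)}$ and $xu=\eta_{\theta(s')}$. There are finitely many choices of $\gamma_{s'}$ and $u$ in $B_\Lambda$. Fix them, and let $x_0,x$ be two possible values. Then $xx_0^{-1}$ moves both $x_0$ and $x_0u$ by at most $2r_0$. These two points are at least $\rho-2r_0=D(2r_0)$ apart. So only finitely many $x$ are possible.
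\end{proof}

\begin{lemma}\label{l.local}
Let $t$ be a block time of $w$. Let $w^-$ be the prefix ending at $t+N$, and $w^+$ the suffix starting at $t-N$. Then $t$ is a cut of $w$ if and only if it is a cut of both $w^-$ and $w^+$. In that case the cuts of $w$ are those of $w^-$ together with those of $w^+$.
\end{lemma}

\begin{proof}
The time $t$ is a gate of $w$ exactly when it is a gate of both $w^\pm$. Suppose it is. For a block time $s>t$ and for $i<t-N$, the condition $d(\gamma_i,\gamma_s)>\rho$ holds automatically by Lemma~\ref{l.gate}(a). So $s$ is a gate of $w$ exactly when it is a gate of $w^+$. The symmetric statement holds for $s<t$. This proves the first claim.

Now let $t$ be a cut of $w$, and let $s>t$ be a cut of $w^+$. For a block time $a<t$, at least half of the block times in $[a,t-N]$ are gates. More than half of those in $[t,s]$ are gates. So $s$ is a cut of $w$. The converse is clear, and $s<t$ is symmetric.
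\end{proof}

The next theorem takes the place of strong contraction.

\begin{theorem}\label{t.shadow}
There is $R$ such that, if $t$ is a cut of a word $w$, then every $d_S$-geodesic $\eta$ from $\gamma_0$ to $\gamma_n$ meets $\gamma_tB_R$.
\end{theorem}

\begin{proof}
Let $R_1=R(12N)$. Define $\theta$ as in Lemma~\ref{l.gate}(b), and put $\theta(0)=0$ and $\theta(n)=|\eta|$. Consider only the gates that are block times. Call such a gate $s$ \emph{close} if $d_S(\eta_{\theta(s)},\gamma_s)\le R_1$, and call $0$ and $n$ close as well.

Suppose $t$ is not close, and let $a<t<b$ be the nearest close times. Since $\eta$ is a geodesic, $\theta(b)-\theta(a)\le b-a+2R_1$. Since $t$ is a cut, there are at least $(b-a)/(2N)-1$ gates in $(a,b)$.

Assume that $b-a\ge8N+2R_1$. Then these gates form at least $(b-a)/(4N)$ consecutive pairs $s<s'$. The sum of $(s'-s)+(\theta(s')-\theta(s))$ over these pairs is at most $3(b-a)$. So some term is at most $12N$, and the corresponding $s$ is close by Lemma~\ref{l.gate}(c). This is a contradiction. Hence $R=8N+3R_1$ works.
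\end{proof}

\subsection{The decomposition and the pressure gap}\label{s.gap}

Let $uv\in\cL$ have a cut at $t=|u|$, and let $\omega$ be its subword on $[t-N,t+N]$. We call $\omega$ the \emph{window}. The \emph{state} of the cut is the pair $(\omega,\cF(u,\omega))$, where
$$
\cF(u,\omega)=\{v':uv'\in\cL\text{ has a cut at $|u|$ with window $\omega$}\}.
$$

\begin{theorem}\label{t.states}
There are finitely many states, and hypothesis (I) holds.
\end{theorem}

\begin{proof}
Take $R$ from Theorem~\ref{t.shadow}. For each $z\in B_{2R}$, record the integer $|uz|-|u|$, and record whether the normal form of $uz$ precedes $u$. There are finitely many possible records. We show that the window and the record determine the state.

Consider two cuts with the same window $\omega$ and the same record, preceded by the words $u_1$ and $u_2$. Let $v\in\cF(u_1,\omega)$. By Lemma~\ref{l.local}, the word $u_2v$ has a cut at $|u_2|$. By Theorem~\ref{t.shadow}, its normal form $\eta$ passes through $u_2z$ for some $z\in B_R$. Hence
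$$
|\eta|=|u_2z|+|z^{-1}v|=|u_2|-|u_1|+|u_1z|+|z^{-1}v|\ge|u_2|+|v|,
$$
so $u_2v$ is a geodesic word.

Write $\eta=\eta'\eta''$ with $|\eta'|=|u_2|$. Then $\eta'$ is the normal form of $u_2z'$ for some $z'\in B_{2R}$. Suppose that $\eta'\ne u_2$. Then $\eta'$ precedes $u_2$. So the normal form of $u_1z'$ has length $|u_1|$ and precedes $u_1$. Appending $\eta''$ to it gives a word that precedes $u_1v$ and represents the same element, which is impossible. Thus $\eta'=u_2$, and then $\eta''=v$ because both are normal forms. This shows that $v\in\cF(u_2,\omega)$, and the number of states is finite.

Now let $u_1v_1$ and $u_2v_2$ be as in (I), with common state $(\omega,\cF)$. Since $v_2\in\cF$, we have $u_1v_2\in\cL$. Its cuts are the required ones by Lemma~\ref{l.local}. The state at a cut $s$ depends only on the first $s+N$ letters, so the states along $u_1$ are correct.

Consider a later cut, at the end of a prefix $m$ of $v_2$, with window $\omega'$. Let $y\in\cF(u_1m,\omega')$. By Lemma~\ref{l.local}, the word $u_1my$ has a cut at $|u_1|$, so $my\in\cF$. Therefore $u_2my$ is in $\cL$ and has a cut at $|u_2|$. By Lemma~\ref{l.local} again, it has a cut at $|u_2m|$. So $y\in\cF(u_2m,\omega')$. The reverse inclusion is symmetric, and the states agree.
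\end{proof}

\begin{theorem}\label{t.gap}
One can choose $\kappa$ and $N$ so that the words of $\cL$ with at most two cuts have growth rate smaller than $h$.
\end{theorem}

\begin{proof}
We use the following form of Pliss's lemma. In a finite sequence of numbers $\zeta_i\ge0$, at most $\alpha^{-1}\sum\zeta_i$ indices begin an interval of average at least $\alpha$. To see this, cover those indices from left to right by disjoint intervals of that kind.

The constants $C,c$ in this proof do not depend on $\kappa$ or $N$. Put $a=\sqrt N$. By~\eqref{e.slow}, there are arbitrarily large $N$ with $\bP_N(\|g\|\le10a)\le C/\sqrt N$. We use only such $N$, and require $a\ge\rho$.

Split a word of length $n$ into $k=\lfloor n/N\rfloor$ full blocks of length $N$ and one final shorter block. Put $H(i)=\|\gamma_i\|$. For each block, let $\xi$ be the maximum of $H(i)-H(i')$ over times $i\le i'$ in it. A full block $[t,t+N]$ is \emph{good} if
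$$
\xi\le a,\qquad d(\gamma_t,\gamma_{t+N})\ge10a,\qquad(\gamma_0|\gamma_{t+N})_{\gamma_t}\le\kappa,
$$
and, when $t>0$, also $(\gamma_{t-N}|\gamma_{t+N})_{\gamma_t}\le\kappa$. Set $\zeta=0$ for good blocks and $\zeta=1+\xi/a$ for all others. The final block has $\zeta\le1+N$.

First let the full blocks be independent with law $\bP_N$, and condition on those before a given block. We have $H(i)-H(i')\le(\gamma_0|\gamma_{i'})_{\gamma_i}$. Apply~\eqref{e.product} inside the block, and then~\eqref{e.shadow}. This gives $\PP(\xi\ge r)\le CN^2e^{-cr}$. The block therefore fails to be good with probability at most
$$
Ce^{-c\kappa}+C/\sqrt N+CN^2e^{-c\sqrt N}.
$$
Let $\beta=1000\log(4C_0)$. Choose $\kappa$, and then $N$, so large that the conditional expectation of $e^{\beta\zeta}$ is always at most $2$. By~\eqref{e.product}, the sum over the full blocks satisfies
$$
\bP_n\Big(\sum\zeta\ge k/1000\Big)\le C_0^{k+1}2^ke^{-\beta k/1000}=C_02^{-k}.
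$$

It remains to find cuts when $\sum\zeta<k/1000$. Call a block time $t$ \emph{regular} if $\zeta$ has average less than $1/10$ on every run of blocks that starts or ends at $t$. The two blocks next to a regular time are good.

Across any block, $H$ increases by at least $8a(1-\zeta)$. Inside it, $H$ drops by at most $a(1+\zeta)$. So if $t$ is regular and $i$ lies in the $m$-th block after $t$, with $m\ge2$, then
$$
H(i)-H(t)\ge8a(m-1)-a-8am/10>\rho.
$$
Also $H(t+N)-H(t)\ge8a$. The same bounds hold for $H(t)-H(i)$ when $i\le t-N$. Hence regular times are gates.

Apply Pliss's lemma in both directions. At most $20(k/1000+1+N)$ block times are not gates. Now apply it to the indicator of the non-gates, with $\alpha=1/2$. At most $80(k/1000+1+N)$ block times are not cuts. For large $n$, this leaves at least $k/2$ cuts.
\end{proof}

Fix these $\kappa$ and $N$. Extend a piece by $N$ letters beyond each end that is a cut. By Lemma~\ref{l.local}, the result is a word of $\cL$ with at most two cuts. So (III) holds, and Theorem~\ref{t.criterion} gives parts (1)--(3) of Theorem~\ref{m.B}. We call the elements of $\cG_j$ \emph{loops}. They have length at least $N$, and $\mu_j$ has an exponential moment.

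Let $Z^j_k$ be the $\mu_j$-walk. For $E\subset G_n$ and $0\le r\le n/2$ we have
\begin{equation}\label{e.transfer}
\bP_n(E)\le Ce^{-cr}+C\max_{j,\ |p|+|s|\le r}\ \sum_{cn\le k\le n}\PP(pZ^j_ks\in E),
\end{equation}
where $p\in\cP_j$ and $s\in\cS_j$. Indeed, the element $pu_1\cdots u_ks$ has $\bP_n$-mass at most $e^{-h(|p|+|s|)}\prod\mu_j(u_i)$. By Theorem~\ref{m.B}(2), the set $\cD^c$ and the terms with $|p|+|s|>r$ contribute at most $Ce^{-cr}$. So do the terms with $k<cn$, for small $c$, by the exponential moment.

\subsection{The uniqueness of the random walk}\label{s.unique}

For two sequences of random elements of $G$, or their laws, write $X_n\approx X_n'$ if the following holds. For every $\vep>0$ there is $R$ such that, for every $n$, some coupling satisfies $\PP(X_n\in B_RX_n'B_R)\ge1-\vep$. This is an equivalence relation.

Concatenate infinitely many independent loops of law $\mu_j$. Let $\nu_j^m$ be the limiting frequency distribution of the subwords of length $m$, viewed as a law on $G_m$.

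\begin{lemma}\label{l.renewal}
We have $\nu_j^n\approx Z^j(n)$. Moreover, $g_n\approx Z^{j_n}(n)$ for a random index $j_n$ independent of the walks.
\end{lemma}

\begin{proof}
The loop covering a given time has length greater than $b$ with probability at most $\sum_{|u|>b}|u|\mu_j(u)$. So its length is tight, uniformly in the time. After this loop, the concatenation starts afresh. Hence the subword on $[t,t+n]$ is $\approx Z^j(n)$, uniformly in $t$. Averaging over $t$ gives the first claim.

By Theorem~\ref{m.B}(2) and~\eqref{e.pure}, with probability close to one we have $g_n=pzs$, where $z\in\Gamma_j$ and $|p|$, $|s|$, $n-|z|$ are bounded. Given $j,p,s$ and $m=|z|$, the element $z$ has the law of $Z^j(m)$ conditioned on $|Z^j(m)|=m$.

By the renewal theorem, the probability $U(m)$ of this event has a positive limit along the multiples of $\gcd\{|u|:u\in\cG_j\}$. Fix a large $b$, and reveal the loops until their total length $T$ exceeds $m-b$. The conditioning changes their law by the density $U(m-T)/U(m)$. For large $b$, uniformly in $m\ge b$, this density is close to $1$ with probability close to $1$. So $z$ can be coupled with an unconditioned walk so that they agree up to a right factor of tight length. This proves the second claim.
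\end{proof}

To compare different indices, we glue an element of one semigroup to an element of another. Fix $0<\vep\le1/100$ and $m\ge1$. Choose $\Lambda_0$, depending only on $\vep$, such that $\sum_{|u|>\Lambda_0}|u|\mu_j(u)\le\vep/10$ for all $j$.

In a product $g=pu_1\cdots u_ks$ of index $j$, a letter is \emph{exceptional} if it belongs to $p$, to $s$, or to a loop longer than $\Lambda_0$. Call $g$ \emph{$n$-typical} if:
\begin{itemize}
\item $n\le|g|\le4n$, and at most $\vep n$ letters are exceptional;
\item in both the first $n$ letters and the last $n$ letters, the empirical distribution of subwords of length $m$ is within $\vep$ of $\nu_j^m$ in total variation.
\end{itemize}
We use the same definition for elements of $\Gamma_j$, with $p$ and $s$ empty.

In each sphere of radius between $n$ and $4n$, the proportion of elements that are not $n$-typical is exponentially small in $n$. This follows from~\eqref{e.transfer}, with $r=\vep n/10$, and Cram\'er's bound. To apply that bound, note that the number of occurrences of a given subword starting in $u_i$ is at most $|u_i|$ and depends only on $u_i,\dots,u_{i+m}$. The relevant sums thus split into $m+1$ sums of independent terms with exponential moments. The same estimate holds in $\Gamma_j\cap G_n$.

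\begin{lemma}\label{l.glue}
There is $R_\vep$, depending only on $\vep$, with the following property. Given $m$, indices $j,j'$ and a finite set $A\subset G$, there are arbitrarily large $n$ and $n$-typical elements $y\in\Gamma_j$, $y'\in\Gamma_{j'}$ of length $n$ such that, for each $x\in A$ and some $f,f'\in F$:
\begin{enumerate}[label={(\alph*)}]
\item $g=yfxf'y'$ belongs to $\cD$ and is $n$-typical;
\item for all but $3\vep n$ times $t\le n$, the prefixes of length $t$ of the normal forms of $y$ and $g$ differ by a right factor in $B_{R_\vep}$;
\item for all but $3\vep n$ times $t\le n$, the suffixes of length $t$ of the normal forms of $y'$ and $g$ differ by a left factor in $B_{R_\vep}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the renewal theorem, there are arbitrarily large $n$ for which $\Gamma_j\cap G_n$ and $\Gamma_{j'}\cap G_n$ both have at least $ce^{hn}$ elements. Choose $y$ and $y'$ from these sets, uniformly and independently.

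For each $x$, choose $f,f'$ so that $(y,f,xf'y')$ and $(yfx,f',y')$ are both junctions of $g$. This is possible because each of the four conditions excludes at most $5$ of the $25$ pairs. By Lemma~\ref{l.junction}, the map $(y,y')\mapsto g$ is at most $Cn^2$-to-one for large $n$. Its image lies in $B_{2n+|x|+C}$. The elements of this ball that are not $n$-typical form an exponentially small proportion. So, with probability tending to one, $y$ and $y'$ are $n$-typical and (a) holds for every $x\in A$.

Let $\gamma$ and $\eta$ be the paths of the normal forms of $y$ and $g$. The times between consecutive loops of $y$ are gates of $y$. By Lemma~\ref{l.junction} and~\eqref{e.neck}, $\eta$ passes within $K+2\delta\le r_0$ of $y$. So Lemma~\ref{l.gate}(b) applies.

Put $\Lambda=4\Lambda_0/\vep$. Discard the first and last loops of $y$, the loops longer than $\Lambda_0$, and the loops $[s,s']$ with $\theta(s')-\theta(s)>\Lambda$. There are at most $4n/\Lambda$ loops of the last kind. So at most $3\vep n$ times are discarded when $n$ is large.

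For a remaining loop, Lemma~\ref{l.gate}(c) gives $d_S(\gamma_s,\eta_{\theta(s)})\le R(\Lambda)$. Both paths are geodesics from $1$, so $|\theta(s)-s|\le R(\Lambda)$. Hence $d_S(\gamma_t,\eta_t)\le2R(\Lambda)+2\Lambda_0$ for $t\in[s,s']$. This is (b). The same argument for the inverse words gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.A}(2)]
Apply Lemma~\ref{l.glue} with $A=\{1\}$, and let $i$ be the index of $g$. Read the subwords of length $m$ of $y$ and of $g$ at the same uniformly chosen time in $[0,n-m]$. By (b) and typicality, this couples $\nu_j^m$ and $\nu_i^m$, up to factors in $B_{R_\vep}$, with probability at least $1-9\vep$. By (c), the same is true of $\nu_{j'}^m$ and $\nu_i^m$.

Since $R_\vep$ does not depend on $m$, we obtain $\nu_j^m\approx\nu_{j'}^m$. Lemma~\ref{l.renewal} now gives $g_n\approx Z^j(n)$ for every $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.B}(4)]
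Let $A$ be finite, and apply Lemma~\ref{l.glue} with $\vep=1/100$ and $m=1$. Write $y_t$ for the prefix of $y$ of length $t$, and $y'_t$ for the suffix of $y'$ of length $t$. Put $R'=R_\vep+\Lambda_0$.

Fix $x\in A$. For at least half of the times $t\le n/3$, the point $y_t$ is within word distance $R'$ of an endpoint of a loop of $g$. The same holds for $g(y'_{t'})^{-1}$, for at least half of the times $t'\le n/3$. By averaging, there are $t,t'$ such that at least a quarter of the $x\in A$ satisfy
$$
y_t^{-1}\,yfxf'y'\,(y'_{t'})^{-1}\in B_{R'}\Gamma_iB_{R'}
$$
for some $f,f',i$. The number of choices of $f,f',i$ and of the two factors in $B_{R'}$ does not depend on $A$. So there are $i$, elements $a,a'$ and a subset $A'$ with $\#A'\ge c\,\#A$, such that $v_x=axa'\in\Gamma_i$ for all $x\in A'$.

It remains to pass from this $i$ to a prescribed $j$. Since $Z^i(n)\approx Z^j(n)$, there is $R$, independent of $A$, such that $\PP(Z^i(n)\in B_R\Gamma_jB_R)\ge3/4$ for all $n$.

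Let $Z,Z'$ be $\mu_i$-walks. Let $\mathbf k$ and $\mathbf n$ be uniform in $\{1,\dots,k\}$ and $\{1,\dots,M\}$, with all four independent. Insert the string of loops spelling $v_x$ after the $\mathbf k$-th term of an independent sequence of loops. The law of the new sequence has a density with respect to the old law. It is the number of occurrences of the string at the $k$ possible positions, divided by its expectation. This density tends to $1$ in $L^1$ as $k\to\infty$.

The element $Z_{\mathbf k}v_xZ'(\mathbf n)$ is the new walk stopped at length $\mathbf n+|Z_{\mathbf k}|+|v_x|$. As $M\to\infty$, the shift has a vanishing effect on the law of $\mathbf n$. So for large $k$, and then large $M$, the law of this element is within $1/4$ of that of $Z^i(\mathbf n)$ in total variation. Therefore
$$
\PP\big(Z_{\mathbf k}v_xZ'(\mathbf n)\in B_R\Gamma_jB_R\big)\ge1/2\qquad\text{for every }x\in A'.
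$$
Some values of $Z_{\mathbf k}$ and $Z'(\mathbf n)$ thus work for half of $A'$. Fixing the two factors in $B_R$ shows that $\Gamma_j$ is large.
\end{proof}

This completes the proof of Theorem~\ref{m.B}. Theorem~\ref{m.A}(1) follows from it, with $\mu=\mu_j$.

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{m.D}]
(1) Write $\widehat A(z)=\sum_{a\in A}z^{|a|}$. By Theorem~\ref{m.B},
$$
\widehat G=\widehat{\cD^c}+\sum_j\frac{\widehat\cP_j\,\widehat\cS_j}{1-\widehat\cG_j}.
$$
Each series on the right converges in a disc of radius larger than $e^{-h}$. In $|z|\le e^{-h}$, the zeros of $1-\widehat\cG_j$ are simple, and each is $e^{-h}$ times a root of unity. Subtracting the polar parts gives the expansion, and $c_n\ge1$ by~\eqref{e.pure}.

(2) Let $H$ be an infinite normal subgroup. Apply largeness to a big finite subset of $H$. Each $\Gamma_j$ then contains two distinct elements in the same coset of $H$. Let $v_j$ be the one with the later normal form.

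The normal form of the least element of a coset cannot contain that of $v_j$ as a subword. The probability that $k$ independent loops avoid the string spelling $v_j$ is exponentially small in $k$. By~\eqref{e.transfer}, the least elements of cosets have growth rate smaller than $h$. This is the growth rate of $G/H$.

(3) Multiplication by a generator, on either side, changes $\phi$ by a bounded amount. By Kingman's theorem and the law of large numbers, $\phi(Z(n))/n$ converges almost surely to a constant. Now apply Theorem~\ref{m.A}.
\end{proof}

For Corollary~\ref{m.C}, put $\phi(g)=d_X(o,go)$. From here on, Gromov products and $\delta$ refer to $X$, and the default base point is $o$. We use three results on random walks. Suppose that $\mu$ has an exponential moment, and that its support generates a semigroup containing two independent loxodromic elements. Then:
\begin{enumerate}[label={(R\arabic*)}]
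\item $\PP(\phi(Z_k)\le ck)\le Ce^{-ck}$ for all $k$ \cite[Theorem 1.1]{Gou};
\item $\PP((Z_k^{\pm1}o|z)\ge r)\le Ce^{-cr}$ for all $k$, $r$ and $z\in X$ \cite[Proposition 2.12]{BMSS};
\item if $\psi:G\to\RR$ satisfies $\psi(Z_1)\in L^2$, and the defects
$$\psi(Z_{k+l})-\psi(Z_k)-\psi(Z_k^{-1}Z_{k+l})$$
are bounded in $L^2$, then for some $b$ the variables $(\psi(Z_k)-bk)/\sqrt k$ converge in law to a centred, possibly degenerate, Gaussian \cite[Theorem 4.2]{MS}.
\end{enumerate}
We also use the standard chain lemma (see~\cite[Section 3]{Gou}). Suppose that $(z_{i-1}|z_{i+1})_{z_i}\le r$ and $d_X(z_i,z_{i+1})\ge2r+4\delta+1$ for all $i$. Then $(z_i|z_l)_{z_k}\le r+2\delta$ for $i<k<l$, and
$$
d_X(z_0,z_k)\ge\sum_{0\le i<k}\big(d_X(z_i,z_{i+1})-2r-2\delta\big).
$$

\begin{proof}[Proof of Corollary~\ref{m.C}]
\emph{Step 1: each $\Gamma_j$ contains two independent loxodromic elements.}
Let $A$ consist of high powers of many pairwise independent loxodromic elements. There is $K$, independent of the power, such that $(x^{\pm1}o|x'^{\pm1}o)\le K-\delta$ for distinct $x,x'\in A$. The analogue of~\eqref{e.schottky} then holds.

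By largeness, a conjugate of $\Gamma_j$ contains $A'b$, where $b\in G$ and $A'\subset A$ has six elements. Discard one of them so that the other five satisfy $(x^{-1}o|bo)\le K$. For these five,
$$
\phi(xb)\ge\phi(x)+\phi(b)-2K,\qquad(xo|xbo)\ge\phi(x)-K.
$$
Write $x\to x'$ if $((xb)^{-1}o|x'o)\le K$. This implies $((xb)^{-1}o|x'bo)\le K+\delta$. At most five arrows are missing, so at least five of the ten pairs are joined in both directions. Two of these pairs share an element, say $x_1\leftrightarrow x_2$ and $x_1\leftrightarrow x_3$.

By the chain lemma, every bi-infinite product of $x_1bx_2b$ and $x_1bx_3b$ traces a quasi-geodesic. So both elements are loxodromic, and no attracting point equals a repelling point. Moreover,
$$
(x_2bo|x_3bo)\le K+2\delta,\qquad((x_2b)^{-1}o|(x_3b)^{-1}o)\le\phi(b)+K.
$$
For a high power, $\phi(x_2b)$ and $\phi(x_3b)$ exceed both bounds by much more than $K+\delta$. By the chain lemma, the two attracting points differ, and so do the two repelling points. Thus (R1)--(R3) apply to every $\mu_j$.

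\emph{Step 2: translation length.}
Let $\log^2n\le r\le\vep_0n$, with $\vep_0$ small. Consider a term $g=pZ^j_ks$ in~\eqref{e.transfer}. Put $U=Z^j_{\lfloor k/2\rfloor}$ and $V=U^{-1}Z^j_ksp$. These are independent, and $g=pUVp^{-1}$. By (R1) and (R2), outside an event of probability $Ce^{-cr}$ we have
$$
\phi(U),\ \phi(V)\ge cn,\qquad(U^{-1}o|Vo),\ (V^{-1}o|Uo)\le r.
$$
The chain lemma then gives $\ell_X(g)\ge\phi(U)+\phi(V)-4r-4\delta$. Hence, by~\eqref{e.transfer},
$$
\bP_n\big(\ell_X(g)<\max\{cn,\ \phi(g)-Cr\}\big)\le Cne^{-cr}.
$$
Taking $r=\vep_0n$ and summing over spheres proves (1). Taking $r=\log^2n$ shows that $(\phi(g_n)-\ell_X(g_n))/\sqrt n\to0$ in probability.

\emph{Step 3: the central limit theorem.}
Let $\bar u$ be the mean length of a step of $\mu$. Let $\lambda$ be the almost sure limit of $\phi(Z_k)/|Z_k|$, which is positive by (R1). Put $\psi(g)=\phi(g)-\lambda|g|$. Word length is additive along the walk. So the defects of $\psi$ are those of $\phi$, and they have uniform exponential tails by (R2). Thus (R3) applies, with $b=0$.

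Write $Z(n)=Z_{k(n)}$. By Chebyshev's inequality, for large $M$ we have $|k(n)-n/\bar u|\le M\sqrt n$ with probability close to one. Let $k_0=\lfloor n/\bar u-M\sqrt n\rfloor$. Since $\psi(Z_l)/l\to0$ almost surely,
$$
\max_{l\le3M\sqrt n}|\psi(Z_{k_0}^{-1}Z_{k_0+l})|=o(\sqrt n)
$$
in probability. The corresponding defects are all $O(\log n)$ with probability tending to one. So $\psi(Z(n))/\sqrt n$ has the same Gaussian limit as $\psi(Z_{k_0})/\sqrt n$.

Finally, $n-|Z(n)|$ is tight. Theorem~\ref{m.A} transfers the limit to $(\phi(g_n)-\lambda n)/\sqrt n$, and Step 2 transfers it to $\ell_X(g_n)$.
\end{proof}

\end{document}
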